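\documentclass[11pt, oneside]{amsart}

\usepackage[text={5.58in,8.5in},centering,letterpaper]{geometry}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}
\newcommand{\step}[1]{\medskip{\bf #1}}

\begin{document}

\title{An obstruction to embedding into $\#_n S^2\times S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n$, we find homology 3-spheres that embed smoothly in a homology 4-sphere but not in $\#_n S^2\times S^2$. No closed orientable 4-manifold with $b_1=0$ contains all of them. The obstruction is an extension theorem for unitary representations of 2-handlebodies with large framings. It also gives ribbon knots with trivial Alexander polynomial and arbitrarily large double slice genus.
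\end{abstract}
\maketitle

The \emph{embedding number} of a closed orientable 3-manifold is the least $n$ for which it embeds smoothly in $\#_nS^2\times S^2$ \cite{AGL}. The usual lower bounds fail for a homology 3-sphere that embeds in a homology 4-sphere. Such a manifold bounds a homology ball, so the $10/8$ arguments of \cite{AGL} and the invariant $q_3$ of \cite{Fr,DLM} say nothing about it, and it embeds topologically in $S^4$ \cite{FQ}. Building on work of Taubes \cite{Taubes} and Donald \cite{Donald} (see also \cite{Daemi}), McDonald \cite{McD1} found manifolds of this kind that do not embed smoothly in $S^4$. He then showed in \cite{McD2} that they embed in $S^2\times S^2$, answering K3 problem 4.28b \cite{K3}. We know of no earlier example with embedding number larger than one. From now on everything is smooth unless we say otherwise, and $\rk$ denotes the least number of generators of a group.

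\begin{theorem}\label{main}
For every $n$ there are infinitely many hyperbolic homology 3-spheres, each embedding in a homology 4-sphere, that are not separating hypersurfaces in any closed connected orientable 4-manifold $X$ with $b_2(X)+3\rk\pi_1(X)\le n$.
\end{theorem}

A closed connected orientable hypersurface separates when $b_1(X)=0$. So the embedding numbers of these manifolds are unbounded, and no closed orientable 4-manifold with $b_1=0$ contains them all. We do not treat nonseparating embeddings, and we do not compute any embedding number exactly.

The examples are easy to describe. An \emph{acyclic handlebody} is an oriented 4-manifold $Z$ with $H_1(Z)=0$ built from a 0-handle, $m$ 1-handles and $m$ 2-handles. For $k=(k_1,\dots,k_m)$, let $Z(k)$ be obtained by adding $k_i$ to the framing of the $i$th 2-handle. ``For large $k$'' will mean whenever all the $k_i$ exceed some constant. Each $Z(k)$ is a homology ball with the same fundamental group $\pi$ as $Z$. Its boundary is a homology 3-sphere whose group surjects onto $\pi$, and which embeds in the double of $Z(k)$, a homology 4-sphere. Theorem~\ref{main} needs a carefully chosen $\pi$, but the phenomenon found in \cite{McD1} needs very little.

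\begin{theorem}\label{generic}
If the fundamental group of an acyclic handlebody $Z$ has a nontrivial finite quotient, then for large $k$ the manifold $\partial Z(k)$ embeds in no homotopy 4-sphere.
\end{theorem}

McDonald's examples are double branched covers of ribbon knots with twisted bands, and we can borrow that construction. The \emph{double slice genus} of a knot is the least genus of an unknotted orientable surface in $S^4$ having the knot as an equatorial cross section \cite{LM}. Meier \cite{Meier} found slice knots that are doubly slice topologically but not smoothly. The lower bounds of \cite{Chen,OP} can be large for slice knots, but they hold topologically, so they vanish on the following ones.

\begin{theorem}\label{knots}
There are ribbon knots with Alexander polynomial $1$, which are therefore topologically doubly slice, whose smooth double slice genus is arbitrarily large.
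\end{theorem}

All three theorems follow from the fact that large framings force representations of $\pi$ to extend over the ambient manifold. To allow $b^+>0$ we need families of representations. Fix $r\ge2$ and a principal $PU(r)$-bundle $P$ over a closed manifold $B$. The conjugation action gives a bundle of groups $G_b\cong SU(r)$, $b\in B$, and a bundle $E$ of their Lie algebras $E_b$. Put $d=r^2-1$ and let $e=w_d(E)\in H^d(B;\Z/2)$. Let $\cG$ be the group of those sections of the bundle of groups that are homotopic to the section $1$. A homomorphism $\rho\colon\pi\to\cG$ gives representations $\rho_b\colon\pi\to G_b$. If $Z(k)\subset X$, we say that $\rho_b$ \emph{extends over} $X$ when it factors through $\pi\to\pi_1(X)$.

\begin{theorem}\label{ext}
Let $Z$ be an acyclic handlebody with group $\pi$, and let $\rho\colon\pi\to\cG$ be a homomorphism. The following holds for large $k$. Suppose that $Z(k)$ is embedded, preserving orientation, in a closed connected oriented 4-manifold $X$, and that $\pi$ normally generates $\pi_1(X)$. Then $e^{b^+(X)}$ restricts to zero on the open set
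\[
U=\{b\in B:\rho_b\text{ does not extend over }X\}.
\]
In particular, if $b^+(X)=0$ then every $\rho_b$ extends.
\end{theorem}

The bound on $k$ does not depend on $X$. One can view Theorem~\ref{ext} as a nonabelian relative of the restrictions on normal Euler numbers of projective planes due to Massey \cite{Massey} and Lawson \cite{Lawson}. To prove it, we move the holonomy on $Z(k)$ from the trivial representation to $\rho_b$, and solve the anti-self-duality equation on $X$ up to a finite-dimensional error. Positivity of the framings keeps the curvature small, so a solution survives to the end, where it must be flat. This degree argument is in the spirit of Gerstenhaber and Rothaus \cite{GR}. The error term is a holonomy perturbation like those of \cite{Floer}, and the role of $w_3$ in measuring $b^+$ is familiar from \cite{Fr,DLM}. Parts 1--4 prove Theorem~\ref{ext}, Part 5 constructs the group we need, and Parts 6 and 7 deduce the other theorems.

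\step{Part 1: Long 2-handles.}
We build 2-handles from many copies of one twisted block. Let $(s,\theta)$ be coordinates on $T^2=\R^2/\Z^2$, and let $\Delta\subset\Delta'$ be the discs of radii $1/8$ and $1/6$ about $(1/2,1/2)$. Fix a function $\chi\colon T^2\to[0,1]$ supported in $\Delta'$ and equal to $1$ on $\Delta$. For an integer $q\ge1$, choose a nonnegative 2-form $\varpi$ supported in $\Delta$ with integral $q$. Take the unit disc bundle over $T^2$ of Euler number $q$, with a connection form $\psi$ that has integral $1$ on the circle fibers and satisfies $d\psi=-\varpi$. We may identify the bundle and the connection with the product ones outside $\Delta$.

Let $\varrho$ be the radius in the fibers. Fix, independently of $q$, a nondecreasing function $f(\varrho)$ that is $-1$ near $0$ and $0$ for $\varrho\ge1/3$. The Thom form is
\[
\omega=d(f\psi)=\kappa_1\,\nu_{\rm fib}+\kappa_2\,\nu_{\rm base},\qquad \nu_{\rm fib}=2\pi\varrho\,d\varrho\wedge\psi,\quad \nu_{\rm base}=ds\wedge d\theta,
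\]
where $\kappa_1=f'/2\pi\varrho$ and $\kappa_2\nu_{\rm base}=-f\varpi$. Both coefficients are nonnegative, $\kappa_1$ is independent of $q$, and $\kappa_2$ is supported over $\Delta$. So $\omega\wedge\omega$ is supported over $\Delta$, and its integral is $q\int_0^1(-2ff')\,d\varrho=q$. For $\delta>0$ give the disc bundle the metric
\[
\lambda^{-1}(ds^2+d\theta^2)+\lambda\big(d\varrho^2+(2\pi\varrho\,\psi)^2\big),\qquad \lambda=\Big(\frac{\kappa_1+\delta}{\kappa_2+\delta}\Big)^{\chi/2}.
\]
Its volume is $\pi$, and $\sqrt2\,|\omega^-|=|\kappa_1/\lambda-\kappa_2\lambda|$. Over $\Delta$ this equals
\[
\frac{\delta\,|\kappa_1-\kappa_2|}{\sqrt{(\kappa_1+\delta)(\kappa_2+\delta)}}\le\sqrt{\delta\max(\kappa_1,\kappa_2)},
\]
which is at most $1$ if we fix $\delta$ small enough. Elsewhere it is at most $\kappa_1$, since there $\kappa_2=0$ and $\lambda\ge1$. Put $\eta=\chi\omega^+/\|\chi\omega^+\|$, where norms without a subscript are $L^2$ norms. We will use the following three properties.
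\begin{enumerate}
\item[(i)] Outside $\Delta'$ the metric is the Euclidean product, and $\omega$ is pulled back from a nonnegative form $\omega_0$ of integral $1$ on the fiber.
\item[(ii)] $\|\omega^-\|$ is bounded independently of $q$.
\item[(iii)] $\eta$ is self-dual, is supported over $\Delta'$, has $\|\eta\|=1$, and satisfies $\int\langle\eta,\omega\rangle\ge\sqrt q$.
\end{enumerate}
The last inequality holds because $\int\langle\eta,\omega\rangle\ge\|\chi\omega^+\|$ and $\|\chi\omega^+\|^2\ge\int\omega\wedge\omega=q$.

Now pull the bundle back to $[0,N]\times\R/\Z$. This gives a \emph{tube} made of $N$ isometric \emph{blocks}, the $j$th lying over $j-1\le s\le j$. Add Euclidean product collars at both ends, and close off the end beyond $s=N$ with a cap $D^2\times D^2$. The result is a disc bundle over a disc, whose Euler number relative to the trivialization at the open end is $qN$. Attach $m$ copies of it to the 1-handlebody of $Z$, preserving orientations and matching these trivializations with the framings of $Z$. We obtain $Z(qN,\dots,qN)$. On the 1-handlebody, the collars and the caps, we use metrics chosen once and for all, independently of $q$ and $N$.

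It suffices to prove Theorem~\ref{ext} for $k=(qN,\dots,qN)$, with a single pair $q,N$. Indeed, if all $k_i\ge qN$, we can blow up $X$ and slide the 2-handles over the new $(-1)$-framed unknots until every $k_i$ is lowered to $qN$. This changes neither $b^+(X)$ nor the map $\pi\to\pi_1(X)$. So assume that $X$ contains $Z(qN,\dots,qN)$, and extend the metric over $X$.

\step{Part 2: The equations.}
Write $\pi=\langle x_1,\dots,x_m\mid R_1,\dots,R_m\rangle$ for the presentation given by the handles. Choose paths $u_i(t)$ in $\cG$, $0\le t\le1$, from $1$ to $\rho(x_i)$. Each $R_i(u(t))$ is then a loop in $\cG$. If we precede each $u_j$ by a loop $\gamma_j$, the class of $R_i(u(t))$ in the abelian group $\pi_1(\cG)$ changes by $\sum_j a_{ij}[\gamma_j]$, where $a_{ij}$ is the exponent sum of $x_j$ in $R_i$. The matrix $(a_{ij})$ is invertible over $\Z$, so we can make all of these loops null-homotopic. Thus there are smooth maps $h_i\colon[0,1]^2\to\cG$ with
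\[
h_i(t,0)=R_i(u(t)),\qquad h_i(t,1)=h_i(0,\tau)=h_i(1,\tau)=1.
\]
Let $\Lambda$ bound all the $|\partial h_i/\partial\tau|$ over $B\times[0,1]^2$. We measure matrices by the Frobenius norm, which is unchanged by unitary multiplication.

Put $n=b^+(X)$ until the end of Part 4. The set $U$ is open because $\operatorname{Hom}(\pi_1(X),SU(r))$ is compact. Every mod 2 homology class is represented by a map from a closed manifold \cite{Thom}. So it is enough to prove the following: \emph{if $M\to B$ is a smooth map from a closed manifold of dimension $dn$ and $\langle e^n,[M]\rangle\ne0$, then $\rho_b$ extends over $X$ for some $b\in M$.} Here and below we pull all the data back to $M$.

Fix a base point $p$ and loops representing the $x_i$ in the interior of the 1-handlebody. The \emph{spine} of the $i$th tube is a fixed path from $p$ to the start of the line $\{\theta=0,\varrho=0\}$, followed by that line. For $0\le j\le N$, let $\ell_{ij}$ be the loop that follows the spine to $s=j$, goes once around the $\theta$ circle, and returns along the spine. We choose the fixed path so that $\ell_{i0}$ is homotopic to the word $R_i$ in the 1-handlebody with its collars.

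For $b\in M$, consider $L^6_1$ connections $A$ on the trivial $G_b$-bundle over $X$, modulo the $L^6_2$ gauge transformations that equal $1$ at $p$. Recall that $L^6_1\subset C^0$ compactly. So holonomy is defined, and we choose conventions that make it multiplicative on based loops. For each block $\beta=(i,j)$, let $\eta_\beta$ be its copy of $\eta$. Let $T_\beta(A)$ be parallel transport from $p$ to the points of the support of $\eta_\beta$. It is taken along the spine to $s=j-1$, and then along straight segments in a fixed trivialization over the square $[0,1]^2$, the same for every block. For $t\in[0,1]$ we seek $b$, $A$, and vectors $\xi_\beta\in E_b$ such that
\begin{gather}
F_A^+=\sum_\beta\eta_\beta\otimes T_\beta(A)\xi_\beta,\label{asd}\\
\hol_A(x_i)=u_i(t)(b),\qquad \hol_A(\ell_{ij})=h_i(t,j/N)(b)\quad(0<j<N).\label{hol}
\end{gather}
There are $mN$ vectors $\xi_\beta$, and $mN$ conditions in \eqref{hol}.

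\step{Part 3: Small solutions stay small.}
We use three standard facts. First, a connection on the Euclidean 4-ball with $\|F\|$ small is gauge equivalent to $d+a$, where $d^*a=0$ and $\|a\|_{L^2_1}\le\mathrm{const}\,\|F\|$ \cite{Uhl}. Second, an anti-self-dual connection with $\|F\|$ small is smooth in suitable local gauges, and satisfies $|F|\le\mathrm{const}\,\|F\|$ on any compact subset of the interior of its domain \cite[\S2.3]{DK}. Third, the holonomies around two homotopic based loops differ by at most the area of the homotopy times the supremum of $|F|$ on it.

\begin{lemma}\label{small}
We can choose $q$, then any sufficiently small $\epsilon>0$, and then $N$, all independently of $X$ and $M$, so that every solution of \eqref{asd} and \eqref{hol} with $\|F_A\|\le\epsilon$ has $\|F_A\|\le\epsilon/2$. If also $t\in\{0,1\}$, then $F_A=0$ and $\xi=0$.
\end{lemma}

\begin{proof}
Write $F=F_A$. We use $c$ for constants that depend only on $Z$ and $r$, and $C$ for constants that may also depend on $q$. Neither depends on $N$, $X$ or $M$. We assume that $\epsilon$ is small in terms of $Z$, $r$ and $q$.

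Let $\Omega$ be the pullback of the disc bundle to the square $[-1/4,5/4]^2$, and let $\Omega'\subset\Omega$ be the part over $[0,1]^2$ with $\varrho\le1/2$. Each block $\beta$ gives a local isometry $\Omega\to X$. Pull $A$ back by it and put $\sigma_\beta=\|F\|_{L^2(\Omega)}$. Together these maps cover almost every point of $X$ at most four times, so
\begin{equation}\label{overlap}
\sum_\beta\sigma_\beta^2\le4\|F\|^2 .
\end{equation}
Fix $\beta=(i,j)$ and write $\sigma=\sigma_\beta$. On $\Omega$ we have $F^+=\eta\otimes T_\beta(A)\xi_\beta$. Hence $|\xi_\beta|\le\sigma$ and $|F^+|\le C\sigma$.

We first choose a gauge. Take a 4-ball in $\Omega$ containing $\Omega'$ in its interior, identify it with the Euclidean ball, and apply the first fact. Then $\|a\|_{L^2_1}\le C\sigma$ and
\[
d^*a=0,\qquad d^+a=F^+-(a\wedge a)^+ .
\]
Here $d^*$ refers to the Euclidean metric and $d^+$ to ours, but the system is still elliptic. For a cutoff function $\zeta$, the elliptic estimate gives
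\[
\|\zeta a\|_{L^3_1}\le C\big(\sigma+\|a\|_{L^4}\|\zeta a\|_{L^{12}}\big).
\]
Since $L^3_1\subset L^{12}$ and $\|a\|_{L^4}$ is small, the last term can be absorbed. This bounds $a\wedge a$ in $L^6$ on a smaller ball, and the $L^6_1$ estimate then gives
\begin{equation}\label{gauge}
\|a\|_{C^0(\Omega')}\le C\|a\|_{L^6_1(\Omega')}\le C\sigma .
\end{equation}
By elliptic regularity, $a$ is smooth away from the support of $\eta$.

Next we estimate the integral of $F\wedge\omega$ over $\Omega'$ in two ways. It equals $\int\langle F^+,\omega^+\rangle-\int\langle F^-,\omega^-\rangle$. By \eqref{gauge}, the function $T_\beta(A)\xi_\beta$ is within $C\sigma^2$ of a constant vector of length $|\xi_\beta|$. So (ii) and (iii) give
\begin{equation}\label{lower}
\Big|\int_{\Omega'}F\wedge\omega\Big|\ge\sqrt q\,|\xi_\beta|-c\sigma-C\sigma^2 .
\end{equation}
For the other estimate, let $\gamma_z$ be the loop $\partial[0,1]^2\times\{z\}$, where $z$ is a point of the fiber with $|z|\le1/2$. By (i) and Stokes' theorem,
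\[
\int_{\Omega'}da\wedge\omega=\int_{z}\Big(\oint_{\gamma_z}a\Big)\,\omega_0 .
\]
The $1/4$-neighborhood of these loops is Euclidean, and $A$ is anti-self-dual there. By the second fact, $|F|\le c\sigma$ on the loops, with $c$ independent of $q$. Thus $|da|\le c\sigma+C\sigma^2$ on the flat annulus from $\gamma_0$ to $\gamma_z$, whose area is at most $2$. So each $\oint_{\gamma_z}a$ is within $c\sigma+C\sigma^2$ of $\oint_{\gamma_0}a$. By \eqref{gauge}, we also have $|F-da|\le C\sigma^2$ and $|\oint_{\gamma_0}a|\le|\hol(\gamma_0)-1|+C\sigma^2$. Therefore
\begin{equation}\label{upper}
\Big|\int_{\Omega'}F\wedge\omega\Big|\le|\hol(\gamma_0)-1|+c\sigma+C\sigma^2 .
\end{equation}
The holonomy around $\gamma_0$ is conjugate to $\hol(\ell_{ij})\hol(\ell_{i,j-1})^{-1}$. Combining \eqref{lower} and \eqref{upper}, we get
\begin{equation}\label{block}
\sqrt q\,|\xi_\beta|\le|\hol(\ell_{ij})-\hol(\ell_{i,j-1})|+c\sigma_\beta+C\sigma_\beta^2 .
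\end{equation}

The holonomies in \eqref{block} are prescribed by \eqref{hol}, except at the ends of the tubes. The loop $\ell_{i0}$ is homotopic to $R_i$ in the interior of the union of the 1-handlebody and the regions $s\le1/4$. The circle $s=N$ bounds a disc in the interior of the union of the cap and the region $s\ge N-1/4$. On these sets $A$ is anti-self-dual, and the metric is independent of $q$ and $N$. By the second and third facts,
\[
|\hol(\ell_{ij})-h_i(t,j/N)(b)|\le c\|F\|\qquad\text{for }j=0\text{ and }j=N .
\]
Take the $\ell^2$ norm of \eqref{block} over all $\beta$. Using \eqref{overlap}, and noting that there are only $2m$ ends, we find
\[
\sqrt q\,|\xi|\le H+c\|F\|+C\|F\|^2,\qquad
H^2=\sum_{i,j}\big|h_i(t,\tfrac jN)(b)-h_i(t,\tfrac{j-1}N)(b)\big|^2 .
\]
The $\eta_\beta$ have disjoint supports, so $|\xi|=\|F^+\|$. Since $X$ is closed and the bundle is trivial, the Chern--Weil formula gives $\|F^+\|=\|F^-\|$. Thus $|\xi|=\|F\|/\sqrt2$. With $c$ and $C$ as in the last display, choose $q$ so that $\sqrt{q/2}\ge c+2$, and then $\epsilon$ so that $C\epsilon\le1$. We conclude that
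\[
\|F\|\le H\le\Lambda\sqrt{m/N}.
\]
Choose $N$ so that the right side is at most $\epsilon/2$. Finally, $H=0$ when $t\in\{0,1\}$.
\end{proof}

\step{Part 4: The representations extend.}
Let $\mathcal S$ be the space of solutions $(t,b,[A],\xi)$ with $\|F_A\|<\epsilon$. We claim that $\mathcal S$ is compact. The vectors $\xi$ are bounded on $\mathcal S$, so $F_A^+$ is uniformly bounded. The argument for \eqref{gauge}, applied on small geodesic balls in $X$, then bounds $F_A$ in $L^6$. This requires $\epsilon$ to be below a threshold, but the threshold is independent of $X$, because small balls are nearly Euclidean and $\|F_A\|$ is scale invariant.

Given a sequence in $\mathcal S$, we may assume that $t$, $b$ and $\xi$ converge. By Uhlenbeck's compactness theorem and the local slice theorem \cite{Uhl,Weh}, after gauge transformations a subsequence of the connections converges weakly in $L^6_1$, hence uniformly, and is in Coulomb gauge relative to its limit. We may also assume that the values at $p$ of the gauge transformations converge. Then the right side of \eqref{asd} and the quadratic terms of the curvature converge uniformly, so the elliptic estimate gives convergence in $L^6_1$. The limit has $\|F_A\|\le\epsilon/2$ by Lemma~\ref{small}, so it lies in $\mathcal S$. This proves the claim.

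The based gauge group acts freely, and the triples $(b,[A],\xi)$ form a Banach manifold fibered over $M$. Near $\mathcal S$, each condition $\hol=g$ in \eqref{hol} can be written as $\log(\hol\cdot g^{-1})=0$ in $E_b$. So $\mathcal S$ is the zero set of a family of sections $\Psi_t$ of a Banach bundle with fiber $L^6(\Lambda^+\otimes E_b)\oplus E_b^{mN}$. These sections are smooth, because parallel transport is a smooth map from $C^0$ connections to $C^0$ functions. For the same reason, the derivative of the right side of \eqref{asd} is compact. The operator $d_A^+$ on the tangent space to the based quotient has index $d(b_1(X)-b^+(X))$. This equals $-dn$, since the perfect group $\pi$ normally generates $\pi_1(X)$. The vectors $\xi_\beta$ balance the conditions \eqref{hol}, and $\dim M=dn$. Hence $\Psi_t$ is Fredholm of index zero.

We now use the standard mod 2 count for Fredholm sections \cite[\S\S4.2--4.3]{DK}. Since $\mathcal S$ is compact, a small perturbation in finitely many directions replaces it by a compact 1-manifold with boundary over $t\in\{0,1\}$. So $\Psi_0$ and $\Psi_1$ have the same number of zeros mod 2. If the zero set of $\Psi_0$ is a closed manifold whose tangent bundle is the kernel of the derivative, then this number is the top Stiefel--Whitney number of the cokernel bundle.

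At $t=0$, Lemma~\ref{small} shows that $A$ is flat and $\xi=0$. The holonomy is trivial on the $x_i$, which normally generate $\pi_1(X)$. So $A$ is the trivial connection, and the zero set is a copy of $M$. The derivative of $\Psi_0$ vanishes along $M$. In the fiber directions it is $L\otimes\mathrm{id}_{E_b}$, up to signs, where $L$ is the real operator
\begin{gather*}
L\colon\big(L^6_1(\Lambda^1)/dL^6_2\big)\oplus\R^{mN}\to L^6(\Lambda^+)\oplus\R^{mN},\\
L(a,\xi)=\Big(d^+a-\sum_\beta\xi_\beta\eta_\beta,\ \oint_{x_i}a,\ \oint_{\ell_{ij}}a\Big).
\end{gather*}
This operator has index $-n$, and it is injective. To see this, suppose that $L(a,\xi)=0$ and let $v\in E_b$ be small and nonzero. The abelian connection $d+a\otimes v$, with the vectors $\xi_\beta v$, solves \eqref{asd} and \eqref{hol} exactly at $t=0$. By Lemma~\ref{small}, $da=0$ and $\xi=0$, and $a$ is exact because $b_1(X)=0$.

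The cokernel bundle is therefore $E^{\oplus n}$, and the count is $\langle e^n,[M]\rangle\ne0$. So there is a solution at $t=1$. It is flat by Lemma~\ref{small}, and its holonomy sends $x_i$ to $\rho_b(x_i)$. This holonomy extends $\rho_b$ over $X$, which proves Theorem~\ref{ext}.\qed

\step{Part 5: A perfect group of sections.}
Fix $n\ge1$ and take $r=2$. We regard $SU(2)$ as the unit quaternions, so $PU(2)=SO(3)$ and $e=w_3(E)$. Let $B=\R P^{2n}\times\R P^n$ and $E=L_1\oplus L_2\oplus(L_1\otimes L_2)$, where the $L_i$ are the tautological line bundles of the factors. With $\alpha_i=w_1(L_i)$ we have $e=\alpha_1\alpha_2(\alpha_1+\alpha_2)$, and so
\[
e^n=\alpha_1^{2n}\alpha_2^n\ne0 .
\]
We need a finitely generated perfect subgroup of $\cG$ that is nontrivial at every point. Such a group cannot be normally generated by one element, since every section of $E$ has a zero. Chen and Lodha \cite{CL} found the first finitely generated perfect groups with that property, but we need the representations themselves. We get them from a fragmentation argument, of the kind used to prove that diffeomorphism groups are perfect.

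\begin{lemma}\label{group}
There is a finitely generated perfect subgroup $\Gamma\subset\cG$ whose image in every $G_b$ is nonabelian.
\end{lemma}

\begin{proof}
Let $I\subset SU(2)$ be a binary icosahedral group containing the quaternions $\mathbf i$ and $\mathbf j$. It is finite and perfect. Cover $B$ by finitely many open sets $V_l$, and trivialize $P$ near the closure of each. For $h\in I$, cut off a logarithm of $h$ to get $h_l\in\cG$ equal to the constant $h$ on $V_l$.

We claim that every element of $\cG$ is a product of commutators $[y,h_l]=yh_ly^{-1}h_l^{-1}$, where $h\in I$ and $y\in\cG$ is supported in $V_l$. The group $\cG$ is generated by sections $\exp v$ with $v$ uniformly small. Using a partition of unity, we may assume that $v$ is supported in one $V_l$. The map $(y_1,y_2)\mapsto[y_1,\mathbf i][y_2,\mathbf j]$ from $SU(2)^2$ to $SU(2)$ is a submersion at $(1,1)$, because the images of $1-\mathrm{Ad}_{\mathbf i}$ and $1-\mathrm{Ad}_{\mathbf j}$ span the Lie algebra. So it has a smooth local right inverse taking $1$ to $(1,1)$. Applying this inverse pointwise to $\exp v$ gives $y_1,y_2\in\cG$ supported in $V_l$, and proves the claim.

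Write each of the finitely many sections $h_l$ as such a product. Let $\Gamma$ be generated by all the $h_l$, together with the conjugates $yh_ly^{-1}$ for every $h\in I$ and every pair $(y,l)$ that occurs in these products. This group is finitely generated, and its image in each $G_b$ contains a copy of $I$.

Fix a pair $(y,l)$ that occurs, and let $\phi(h)\in H_1(\Gamma)$ be the class of $yh_ly^{-1}$ minus the class of $h_l$. For $h,h'\in I$, the section $w=h_lh'_l(hh')_l^{-1}$ equals $1$ on $V_l$, so $ywy^{-1}=w$. Taking classes in $H_1(\Gamma)$, this says that $\phi(h)+\phi(h')-\phi(hh')=0$. Thus $\phi$ is a homomorphism, and it vanishes because $I$ is perfect. Hence every commutator $[y,h_l]$ in our products is zero in $H_1(\Gamma)$. It follows that each $h_l$ is zero there, and then so is each generator $yh_ly^{-1}$.
\end{proof}

\step{Part 6: The boundaries do not embed.}
We apply Theorem~\ref{ext} to both sides of a hypersurface and compare the results. This replaces the pushout argument of \cite{McD1}.

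\begin{proposition}\label{twosides}
Let $Z$ be an acyclic handlebody whose group $\pi$ surjects onto the group $\Gamma$ of Lemma~\ref{group}. For large $k$, the manifold $Y=\partial Z(k)$ is not a separating hypersurface in any closed connected orientable $X$ with $b_2(X)+3\rk\pi_1(X)\le n$.
\end{proposition}

\begin{proof}
Let $\rho\colon\pi\to\Gamma\subset\cG$ be the surjection, and take $k$ large enough for Theorem~\ref{ext}. Suppose that $X=X_1\cup_YX_2$, and put $g=\rk\pi_1(X)$. The quotient of $\pi_1(X_i)$ by the normal closure of $\pi_1(Y)$ is also a quotient of $\pi_1(X)$. So we can kill it by surgery on $g$ circles in the interior of $X_i$. Call the result $X_i'$. The group of $X'=X_1'\cup_YX_2'$ is still generated by $g$ elements.

Orient the closed manifold $W_i=Z(k)\cup_YX_i'$ compatibly with $Z(k)$. Its group is normally generated by $\pi$. Surgery on a circle preserves the signature and raises $b_2$ by at most $2$, so $b^+(W_i)\le b_2(X_i)+g$. By Theorem~\ref{ext}, the class $e^{b_2(X_i)+g}$ vanishes on the open set $U_i$ of those $b$ for which $\rho_b$ does not extend over $W_i$.

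Let $K=B\setminus(U_1\cup U_2)$. For $b\in K$, the two extensions of $\rho_b$ agree on $\pi_1(Y)$, so they combine to give a representation of $\pi_1(X')$. Lift the generators $x_j$ of $\pi$ to $\pi_1(Y)$, and write the images of the lifts as words in $g$ generators of $\pi_1(X')$. These words define a smooth map $w\colon SU(2)^g\to SU(2)^m$ that commutes with conjugation. For $b\in K$, the tuple $(\rho_b(x_j))_j$ lies in the image of $w$, in any trivialization of $P$ at $b$.

We use this to show that $e^g$ vanishes near $K$. For $y\in SU(2)^m$ and $v=(v_j,v_{jl})\in\R^{m+m^2}$, put
\[
s_v(y)=\sum_jv_j\im y_j+\sum_{j,l}v_{jl}\,\im y_j\times\im y_l\in\R^3 .
\]
This is $SO(3)$-equivariant in $y$. If the $y_j$ do not all commute, then $v\mapsto s_v(y)$ is onto. Let $O\subset SU(2)^g$ be the open set on which the entries of $w$ do not all commute. By Sard's theorem, for generic $v^1,\dots,v^g$ the map $(s_{v^1}\circ w,\dots,s_{v^g}\circ w)\colon O\to\R^{3g}$ is transverse to $0$, so its zero set is discrete. But $SO(3)$ acts freely on that zero set, so it is empty. As every $\rho_b$ is nonabelian, evaluating the $s_{v^a}$ on $(\rho_b(x_j))_j$ gives a section of $E^{\oplus g}$ with no zero on $K$. Thus $e^g$ vanishes on an open set $U_3\supset K$. (When $g=0$, the sets $O$ and $K$ are empty, and we take $U_3$ empty.)

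The open sets $U_1,U_2,U_3$ cover $B$, so the product of three classes that vanish on them respectively is zero. Since $b_2(X_1)+b_2(X_2)=b_2(X)$, we get $e^{b_2(X)+3g}=0$. As $e^n\ne0$, it follows that $b_2(X)+3g>n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $x_1,\dots,x_m$ generate $\Gamma$. Since $\Gamma$ is perfect, each $x_i$ equals a word $w_i$ in the commutator subgroup of the free group on these letters. The group $\pi=\langle x_i\mid x_iw_i^{-1}\rangle$ is perfect and surjects onto $\Gamma$. Represent its relators by a link in $\#_mS^1\times S^2$. By Myers \cite{Myers}, any link in a closed orientable 3-manifold is homotopic to one with hyperbolic complement, so we may assume that ours is hyperbolic. Attaching 2-handles along it gives an acyclic handlebody $Z$. By Thurston's Dehn surgery theorem \cite{Thurston}, $\partial Z(k)$ is hyperbolic for large $k$, and its volume tends to that of the link complement from strictly below. So infinitely many distinct manifolds occur. Each embeds in the double of $Z(k)$, and Proposition~\ref{twosides} gives the rest.
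\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}]
The regular representation of the finite quotient is a nontrivial homomorphism $\rho\colon\pi\to U(r)$, and it lands in $SU(r)$ because $\pi$ is perfect. Apply Theorem~\ref{ext} with $B$ a point. Suppose that $Y=\partial Z(k)$ splits a homotopy 4-sphere into $X_1$ and $X_2$. Each $Z(k)\cup_YX_i$ is a homology 4-sphere whose group is normally generated by $\pi$, so for large $k$ the representation $\rho$ extends over both. The extensions agree on $\pi_1(Y)$, where they are nontrivial. They combine to give a nontrivial representation of the trivial group $\pi_1(X_1\cup_YX_2)$, which is absurd.
\end{proof}

\step{Part 7: Double slice genus.}
It remains to prove Theorem~\ref{knots}, which we do by realizing $Z$ as a double branched cover. Let $\Gamma$ be as in Lemma~\ref{group}, and let $Q=(\Gamma\times\Gamma)\rtimes\langle\tau\rangle$, where the involution $\tau$ swaps the factors. Choose a finite generating set $S$ of $\Gamma$. Let $g_1,\dots,g_m$ list the elements $(a,1)$, where $a$ lies in $S$ or is a product of two elements of $S$. Map the free group $\Phi$ on $\mu_0,\dots,\mu_m$ to $Q$ by $\mu_0\mapsto\tau$ and $\mu_i\mapsto g_i\tau g_i^{-1}$.

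This map is onto. Its image contains $(a,a^{-1})$ for each listed $a$, and hence $(1,a^{-1}b^{-1}ab)$ for $a,b\in S$. It also contains all conjugates of the latter elements in $1\times\Gamma$. So it contains $1\times\Gamma$, because $\Gamma$ is perfect, and it contains $\tau$. It follows that the second derived subgroup $\Phi''$ maps onto $Q''=\Gamma\times\Gamma$. Choose $w_i\in\Phi''$ mapping to $g_i$.

Take an unlink with meridians $\mu_0,\dots,\mu_m$, and join the $0$th component to the $i$th by a band that follows the word $w_i$. This gives a ribbon disc whose exterior has group
\[
D=\langle\mu_0,\dots,\mu_m\mid\mu_i=w_i\mu_0w_i^{-1}\rangle ,
\]
which surjects onto $Q$. Since $w_i\in\Phi''$, we have $D/D''=\Z$, so $D'$ is perfect. The exterior has the homotopy type of a 2-complex of Euler characteristic zero, so its infinite cyclic cover is acyclic. By duality, the boundary knot has Alexander polynomial $1$. Such a knot bounds a locally flat disc with group $\Z$, whose double is topologically unknotted \cite[\S11.7]{FQ}. So the knot is topologically doubly slice. All of this remains true if we add full twists to the bands.

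The double cover $Z$ of $B^4$ branched over the ribbon disc has one 0-handle, $m$ 1-handles, and one 2-handle for each band. A full twist in a band leaves the attaching circle alone and changes its framing by $\pm2$, according to the handedness \cite[\S6.3]{GS}. The group of $Z$ is the index two subgroup of $D/\langle\!\langle\mu_0^2\rangle\!\rangle$, which is the image of $D'$. It is therefore perfect, and it surjects onto $\Gamma\times\Gamma$. So $Z$ is an acyclic handlebody to which Proposition~\ref{twosides} applies.

Add $j$ full twists of the appropriate handedness to every band, and call the resulting ribbon knot $K_j$. Its double branched cover is $\partial Z(2j,\dots,2j)$. If $K_j$ is a cross section of an unknotted surface of genus $g$, then this cover embeds in the double cover of $S^4$ branched over the surface, which is $\#_gS^2\times S^2$. For large $j$, Proposition~\ref{twosides} gives $2g>n$. Since $n$ was arbitrary, this proves Theorem~\ref{knots}.\qed

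\begin{thebibliography}{99}

\bibitem{AGL} P.~Aceto, M.~Golla and K.~Larson, \emph{Embedding 3-manifolds in spin 4-manifolds}, J. Topol. 10 (2017).

\bibitem{K3} R.~\.I.~Baykur, R.~Kirby and D.~Ruberman (eds.), \emph{K3: a new problem list in low-dimensional topology}, Amer. Math. Soc., 2026.

\bibitem{CL} L.~Chen and Y.~Lodha, \emph{The Wiegold problem and free products of left-orderable groups}, preprint, 2025.

\bibitem{Chen} W.~Chen, \emph{A lower bound for the double slice genus}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem{Daemi} A.~Daemi, \emph{Chern--Simons functional and the homology cobordism group}, Duke Math. J. 169 (2020).

\bibitem{DLM} A.~Daemi, X.~Liu and M.~Miller Eismeier, \emph{Instantons, indefinite 4-manifolds, and Dehn surgery}, arXiv:2608.27904.

\bibitem{Donald} A.~Donald, Ph.D. thesis, University of Glasgow, 2013.

\bibitem{DK} S.~K.~Donaldson and P.~B.~Kronheimer, \emph{The geometry of four-manifolds}, Oxford Univ. Press, 1990.

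\bibitem{Floer} A.~Floer, \emph{An instanton-invariant for 3-manifolds}, Comm. Math. Phys. 118 (1988).

\bibitem{FQ} M.~H.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton Univ. Press, 1990.

\bibitem{Fr} K.~A.~Fr{\o}yshov, \emph{Mod 2 instanton homology and 4-manifolds with boundary}, preprint, 2023.

\bibitem{GR} M.~Gerstenhaber and O.~S.~Rothaus, \emph{The solution of sets of equations in groups}, Proc. Nat. Acad. Sci. U.S.A. 48 (1962).

\bibitem{GS} R.~E.~Gompf and A.~I.~Stipsicz, \emph{4-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.

\bibitem{Lawson} T.~Lawson, \emph{Normal bundles for an embedded $\R P^2$ in a positive definite 4-manifold}, J. Differential Geom. 22 (1985).

\bibitem{LM} C.~Livingston and J.~Meier, \emph{Doubly slice knots with low crossing number}, New York J. Math. 21 (2015).

\bibitem{Massey} W.~S.~Massey, \emph{Proof of a conjecture of Whitney}, Pacific J. Math. 31 (1969).

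\bibitem{McD1} C.~McDonald, \emph{Surface slices and homology spheres}, arXiv:2202.02696.

\bibitem{McD2} C.~McDonald, \emph{An embedding into $S^2\times S^2$}, arXiv:2607.27619.

\bibitem{Meier} J.~Meier, \emph{Distinguishing topologically and smoothly doubly slice knots}, J. Topol. 8 (2015).

\bibitem{Myers} R.~Myers, \emph{Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. 49 (1993).

\bibitem{OP} P.~Orson and M.~Powell, \emph{A lower bound for the doubly slice genus from signatures}, New York J. Math. 27 (2021).

\bibitem{Taubes} C.~H.~Taubes, \emph{Gauge theory on asymptotically periodic 4-manifolds}, J. Differential Geom. 25 (1987).

\bibitem{Thom} R.~Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. 28 (1954).

\bibitem{Thurston} W.~P.~Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

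\bibitem{Uhl} K.~K.~Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).

\bibitem{Weh} K.~Wehrheim, \emph{Uhlenbeck compactness}, European Math. Soc., 2004.

\end{thebibliography}

\end{document}
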